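\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[french,english]{babel}
\usepackage{amsmath,amssymb,amsthm,lmodern,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Convergent normal forms of smooth Hamiltonians]{On the integrability of smooth Tonelli Hamiltonians with a convergent normal form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\selectlanguage{french}
\begin{abstract}
Soit $H$ un hamiltonien de Tonelli sur $\T^2\times\R^2$, de classe $C^\infty$ et analytique dans les fibres. Si sa forme normale de Birkhoff converge en un tore KAM, alors $H$ est intégrable au voisinage de ce tore dans son niveau d'énergie.
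\end{abstract}
\selectlanguage{english}
\begin{abstract}
Let $H$ be a $C^\infty$ Tonelli Hamiltonian on $\T^2\times\R^2$ that is analytic in the momentum, such as the Hamiltonian of any smooth Riemannian metric. We prove that if the Birkhoff normal form converges at one KAM torus, then a neighborhood of this torus in its energy level is smoothly foliated by Aubry sets. No analyticity in the position is assumed.
\end{abstract}

\section{Introduction}

A Tonelli Hamiltonian $H(x,p)$ on $\T^2\times\R^2$ has one Aubry set for each cohomology class $c\in\R^2$, and its energy is Mather's function $\alpha(c)$. Arnaud \cite{Arn} and Zhang \cite{Zha} showed that the linearized flow along an Aubry set controls its shape, since the Green bundles bound its tangent cones. We ask how far infinitesimal data along one Aubry set control the \emph{neighboring} Aubry sets.

We use the following terms.
\begin{itemize}
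\item $H$ is \emph{fiberwise analytic} if it extends to a neighborhood of $\T^2\times\R^2$ in $\T^2\times\CC^2$ as a $C^\infty$ function holomorphic in $p$. This includes all geodesic, mechanical and exact magnetic Hamiltonians with $C^\infty$ coefficients.
\item A \emph{KAM torus} is an invariant graph of a $C^\infty$ closed one-form on which the flow is $C^\infty$ conjugate to a Diophantine linear flow. It is the Aubry set of its class $c_0$.
\item At such a class, $\alpha$ has an asymptotic Taylor expansion to all orders. This formal series is the \emph{Birkhoff normal form} of the torus. The curve $\{\alpha=\alpha(c_0)\}$, written as a graph, then also has an asymptotic Taylor series at $c_0$.
\end{itemize}

Convergence of the normal form has been studied for real analytic systems. Pérez-Marco \cite{PM} proved that it either always converges or generically diverges. Krikorian settled this alternative; for invariant circles his result is the following.

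\begin{thm}[\cite{Kri}]
The Birkhoff normal form of a real analytic symplectic map of the annulus at a Diophantine invariant circle is in general divergent.
\end{thm}

His proof shows that convergence forces the complement of the invariant circles to have unusually small measure. This leads to the question of whether convergence implies integrability. For analytic systems whose normal form has a special shape, see \cite{EFK}, \cite{LS}.

For general $C^\infty$ Hamiltonians the answer is negative. One can add to $\frac12|p|^2$ a perturbation that is flat along one torus and creates hyperbolic periodic orbits accumulating on it, and the normal form does not change. Our main result is that analyticity in $p$ alone is enough for a positive answer.

\begin{thm}\label{thm:main}
Let $H$ be a $C^\infty$ fiberwise analytic Tonelli Hamiltonian on $\T^2\times\R^2$, and let $\cT$ be a KAM torus with class $c_0$ and energy $E$. The following are equivalent.
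\begin{enumerate}
\item The Taylor series of the curve $\{\alpha=E\}$ at $c_0$ converges.
\item A neighborhood of $\cT$ in $\{H=E\}$ has a $C^\infty$ foliation by invariant Lagrangian graphs, with $\cT$ as a leaf.
\end{enumerate}
In particular, (2) holds if the Birkhoff normal form of $\cT$ converges.

When these conditions hold, $\{\alpha=E\}$ is a real analytic curve near $c_0$. The leaves near $\cT$ are the Aubry sets of its points, they depend analytically on the class, and on each of them the orbits form a smoothly linearizable foliation.
\end{thm}

Condition (1) is purely formal: we do not assume that the series sums to the actual curve. For geodesic flows it can be tested on a single sequence of closed geodesics, however sparse.

\begin{cor}\label{cor:length}
Let $g$ be a $C^\infty$ Riemannian metric on $\T^2$ with a KAM torus whose rotation vector has direction $v$. Let $\ell(k)$ be the least length of a closed curve in the class $k\in\Z^2$. Suppose that $\ell(k_n)=F(k_n)$ along a sequence with $k_n/|k_n|\to v$, where $F$ is positively homogeneous of degree one and real analytic near $v$. Then an open neighborhood of the torus is smoothly foliated by invariant tori.
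\end{cor}

We also obtain an explicit criterion for divergence.

\begin{cor}\label{cor:div}
Let $H$ be as in Theorem~\ref{thm:main}. If all periodic orbits of energy $E$ are nondegenerate, then the Birkhoff normal form diverges at every KAM torus of energy $E$. In particular, it diverges at every KAM torus of a $C^\infty$ generic Riemannian metric on $\T^2$.
\end{cor}

The proof makes the cohomology class complex. For analytic systems this is a well established way to study KAM tori and Mather's functions, see \cite{CMS}, \cite{CMSS}, and the recent papers \cite{FKT}, \cite{Hel}. Here we keep $x$ real and use that the Hamilton--Jacobi equation becomes elliptic. The same mechanism appears in the complex rotation numbers of circle maps \cite{IM}, the complex eikonal equation \cite{MT}, the complex Burgers equation \cite{KO}, and transport twistor spaces \cite{BP}. It is special to two degrees of freedom, and we claim nothing in higher dimension.

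Section~\ref{sec:complex} constructs the complex solutions. In Section~\ref{sec:measure} we attach a positive measure to every approximate foliation, and show that the approximation can be improved wherever this measure is small. Section~\ref{sec:proof} proves that the remaining obstructions cannot accumulate at $c_0$ if the series converges. This last step is modelled on the Pringsheim--Landau theorem on transforms of positive measures.

\section{Complex solutions of the Hamilton--Jacobi equation}
\label{sec:complex}

\subsection{Reduction and formal solutions}

Diffeomorphisms of $\T^2$ and translations by closed one-forms preserve our hypotheses, and act affinely on cohomology. We may therefore use coordinates $(t,x)$ on $\T^2$ in which $\cT$ is the zero section, $c_0=0$, and the flow on $\cT$ has constant velocity $\kappa(1,\omega)$, with $\kappa>0$ and $\omega$ Diophantine.

By the implicit function theorem, near $\cT$ the energy level is given by
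\[
p_t+h(t,x,p_x)=0 .
\]
The function $h(t,x,p)$ is smooth, holomorphic for small $|p|$, and real for real $p$. It satisfies
\[
h(t,x,0)=0,\qquad h_p(t,x,0)=\omega,\qquad h_{pp}(t,x,0)>0 .
\]

We write $\|\cdot\|_k$ for the norm of the Sobolev space $H^k=H^k(\T^2,\CC)$. An integral with no measure indicated is taken over $\T^2$. Fix $\delta>0$ so small that $\|\psi\|_3\le3\delta$ implies $|\psi|\le\frac12$ and
\begin{equation}\label{eq:convex}
c\le\Re h_{pp}(t,x,\psi)\le C ,
\end{equation}
and that $\psi\mapsto h(\psi)=h(t,x,\psi)$ and $\psi\mapsto h_p(\psi)$ are bounded holomorphic maps from this ball to $H^3$. Positive constants $c,C$ depend only on $H$ and $\cT$.

A function $\psi$ on $\T^2$ has \emph{class} $s\in\CC$ if $\int_0^1\psi(t,x)\,dx=s$ for every $t$. Set $\Pi f=f-\int_0^1f\,dx$. Let $D=\partial_t\partial_x^{-1}\Pi$ be the Fourier multiplier equal to $n/m$ on $e^{2\pi i(nt+mx)}$ when $m\neq0$, and to $0$ when $m=0$. It is real, self-adjoint on $L^2$, and bounded from $H^{k+1}$ to $H^k$. Define
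\[
\cE(\psi)=D\psi+\Pi h(\psi),\qquad
\cA(\psi)=\int\Big(\tfrac12\psi\,D\psi+K(t,x,\psi)\Big),
\]
where $K_p=h$ and $K(t,x,0)=0$. If $\psi$ has class $s$, then
\begin{equation}\label{eq:form}
\big(\cE(\psi)-h(\psi)\big)\,dt+\psi\,dx
\end{equation}
is a closed form of cohomology $(-\int h(\psi),s)$. Thus real smooth solutions of $\cE(\psi)=0$ give invariant Lagrangian graphs of energy $E$. For $\phi$ of class $0$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\cA(\psi+\phi)=\cA(\psi)+\int\cE(\psi)\phi+\frac12\int\phi\,\big(D+h_p(\psi)\big)\phi+O(\|\phi\|_3^3).
\end{equation}

We recall (see \cite{CIPP}, \cite{Fat}) that every smooth closed form $\theta$ satisfies
\begin{equation}\label{eq:minmax}
\min_{\T^2}H\circ\theta\le\alpha([\theta])\le\max_{\T^2}H\circ\theta .
\end{equation}
Taking $\theta$ constant shows that the convex function $\alpha$ is differentiable at $0$, with gradient $\kappa(1,\omega)$. Hence near $0$ its slopes in the first variable are at least $\kappa/2$, and $\{\alpha=E\}$ is a graph $\{(-\sigma(s),s)\}$.

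\begin{lem}\label{lem:formal}
There are real smooth functions $\chi_j$, $j\ge2$, of class $0$ such that $L_N(s)=s+\sum_{j=2}^Ns^j\chi_j$ satisfies $\|\cE(L_N(s))\|_3=O(|s|^{N+1})$ for every $N$. For real $s\to0$,
\begin{equation}\label{eq:sigma}
\sigma(s)=\int h(L_N(s))+O(s^{N+1})=\frac{d}{ds}\cA(L_N(s))+O(s^{N+1}).
\end{equation}
\end{lem}

\begin{proof}
At order $s^j$ the equation is $(D+\omega)\chi_j=\Pi f_j$, where $f_j$ is a real smooth function determined by the earlier terms. It has a smooth solution of class $0$ because $\omega$ is Diophantine.

Applying \eqref{eq:minmax} to the form \eqref{eq:form} with $\psi=L_N(s)$ gives the first equality in \eqref{eq:sigma}. Since $L_N'$ has class $1$,
\[
\frac{d}{ds}\cA(L_N)=\int L_N'\big(DL_N+h(L_N)\big)=\int L_N'\,\cE(L_N)+\int h(L_N),
\]
which gives the second.
\end{proof}

In particular $\sigma(s)=\omega s+\frac12s^2\int h_{pp}(t,x,0)+O(s^3)$. Condition (1) of Theorem~\ref{thm:main} says that the full asymptotic series of $\sigma$ converges.

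\subsection{The elliptic equation}

\begin{lem}\label{lem:resolvent}
Suppose $\|a\|_3\le C$ and $\Im a\ge c\eta$, where $0<\eta\le1$. Then $D+\Pi a$ is invertible on $\Pi L^2$. The operator $T=(D+\Pi a)^{-1}\Pi$ satisfies
\[
\|Tf\|_0\le C\eta^{-1}\|f\|_0,\qquad\|Tf\|_3\le C\eta^{-4}\|f\|_3,\qquad\int g\,Tf=\int f\,Tg,
\]
and
\begin{equation}\label{eq:sign}
-\Im\int\bar f\,Tf=\int(\Im a)\,|Tf|^2 .
\end{equation}
\end{lem}

\begin{proof}
For $\phi$ of class $0$ in the domain of $D$, we have
\[
\Im\int\bar\phi\,(D+\Pi a)\phi=\int(\Im a)|\phi|^2 .
\]
The adjoint satisfies the same identity with the opposite sign. This gives invertibility, the $L^2$ bound and \eqref{eq:sign}. The symmetry holds because $D$ is real and self-adjoint.

For a derivative of order $1\le j\le3$, the Sobolev embeddings give $\|[\partial^j,a]\phi\|_0\le C\|\phi\|_{j-1}$. Using difference quotients, we obtain
\[
\|Tf\|_j\le C\eta^{-1}\big(\|f\|_j+\|Tf\|_{j-1}\big),
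\]
and the $H^3$ bound follows.
\end{proof}

Let $\Im s>0$. There is at most one solution of $\cE(\psi)=0$ of class $s$ with $\|\psi\|_3\le2\delta$ and $\Im\psi>0$. Indeed, the difference of two such solutions satisfies $(D+\Pi a)\phi=0$, where $a$ is the average of $h_p$ along the segment joining them, and $\Im a>0$ by \eqref{eq:convex}. When this solution exists, we denote it by $\psi_s$ and set
\[
A(s)=\cA(\psi_s),\qquad\psi_{\bar s}=\overline{\psi_s}.
\]
Note that $|A(s)|\le C$.

\begin{prop}\label{prop:exact}
Let $\eta=\Im s>0$ be small. Suppose $P$ has class $s$, that $\|P\|_3\le\delta$ and $\Im P\ge\eta/2$, and that $e=\cE(P)$ satisfies $\|e\|_3\le\eta^9$. Let $T$ be the operator associated with $a=h_p(P)$. Then $\psi_s$ exists, $\Im\psi_s\ge\eta/4$, and
\begin{align*}
\|\psi_s-P\|_3&\le C\eta^{-4}\|e\|_3,\\
\|\psi_s-P+Te\|_3&\le C\eta^{-12}\|e\|_3^2,\\
\Big|A(s)-\cA(P)+\frac12\int e\,Te\Big|&\le C\eta^{-12}\|e\|_3^3 .
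\end{align*}
Moreover, for every $k$,
\begin{equation}\label{eq:high}
\|\psi_s\|_k\le C_k\,\eta^{-k}.
\end{equation}
If $P$ depends holomorphically on $s$ and satisfies these assumptions on an open set, then $\psi_s$ and $A(s)$ are holomorphic there.
\end{prop}

\begin{proof}
Write $\psi=P+\phi$ and $G(\phi)=h(P+\phi)-h(P)-a\phi$. The equation becomes
\[
\phi=-T\big(e+G(\phi)\big).
\]
The map $G$ vanishes to second order at $0$. So the right side maps an $H^3$ ball of radius $C\eta^{-4}\|e\|_3$ to itself, with Lipschitz constant at most $C\eta^{-8}\|e\|_3\le C\eta$. The contraction principle gives existence, holomorphic dependence and the first two estimates. Since $|\phi|\le C\eta^5$, we also have $\Im\psi_s\ge\eta/4$.

By \eqref{eq:taylor} and the equation,
\[
\cA(P+\phi)-\cA(P)=\frac12\int e\phi+O(\|\phi\|_3^3),
\]
which yields the third estimate.

For \eqref{eq:high}, apply a derivative of order $k\ge2$ to the equation:
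\[
\big(D+\Pi h_p(\psi_s)\big)\partial^k\psi_s=-\Pi\Big(\partial^k\big[h(\psi_s)\big]-h_p(\psi_s)\,\partial^k\psi_s\Big).
\]
The function $\psi_s$ is bounded in $C^1$. The Gagliardo--Nirenberg inequality therefore bounds the right side in $L^2$ by $C_k(1+\|\psi_s\|_{k-1})$. The $L^2$ bound of Lemma~\ref{lem:resolvent}, again with difference quotients, gives \eqref{eq:high} by induction.
\end{proof}

\section{Approximate foliations and the resonance measure}
\label{sec:measure}

For $\xi\in\R$, let $\Delta(\xi,r)$ be the complex disc with center $\xi$ and radius $r$. We always write $\eta=\Im s$. A holomorphic map $f$ from such a disc to a space of functions is \emph{real} if $f(\bar s)=\overline{f(s)}$. All radii are at most a small constant $r_0$, depending only on $H$ and $\cT$. The numerical exponents below are chosen for convenience.

We call $(\xi,r)$ \emph{good} if there is a real holomorphic map $P:\Delta(\xi,r)\to H^3$ such that $P(s)$ has class $s$ and
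\begin{equation}\label{eq:good}
\|P(s)\|_3+\|P'(s)-1\|_3\le\delta-r,\qquad\|\cE(P(s))\|_3\le r^{200}
\end{equation}
on the whole disc. For real $s$, the graphs of $P(s)$ then form an almost invariant foliation.

Fix a good pair $(\xi,r)$ and such a map $P$, and put $e(s)=\cE(P(s))$. Since $|P'-1|\le\frac12$, we have $\Im P(s)\ge\eta/2$ for $\eta>0$. So the operator $T(s)$ associated with $a=h_p(P(s))$ is defined on the entire upper half disc, and by conjugation on the lower one. For $\eta\ge r^3$, Proposition~\ref{prop:exact} applies and gives
\begin{gather}
\|\psi_s-P\|_3\le Cr^{188},\qquad\|\psi_s-P+Te\|_3\le Cr^{364},\label{eq:first}\\
\Big|A(s)-\cA(P)+\frac12\int e\,Te\Big|\le Cr^{564}.\label{eq:second}
\end{gather}

The next proposition shows that the singularities of the quadratic term in \eqref{eq:second} have a sign.

\begin{prop}\label{prop:positive}
Let $f:\Delta(\xi,r)\to L^2$ be real holomorphic with $\|f\|_0\le\epsilon$. There is a unique positive measure $\nu_f$ on $I=(\xi-r/2,\xi+r/2)$, of mass at most $C\epsilon^2$, such that
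\[
\int f(s)\,T(s)f(s)+\int_I\frac{d\nu_f(\lambda)}{\lambda-s}
\]
extends to a real holomorphic function on $\Delta(\xi,r/2)$.
\end{prop}

\begin{proof}
Let $Q(s)=\int f\,Tf$. On the upper half of $\Delta(\xi,3r/4)$, Cauchy's estimate gives
\[
\|f(s)-\overline{f(s)}\|_0=\|f(s)-f(\bar s)\|_0\le C\eta\epsilon/r .
\]
Hence, by \eqref{eq:sign},
\[
-\Im Q\ge c\eta\|Tf\|_0^2-C\eta\,\frac{\epsilon}{r}\,\|Tf\|_0\ge-C\eta\,\frac{\epsilon^2}{r^2}.
\]
Thus $-\Im Q+C\eta\epsilon^2r^{-2}$ is a nonnegative harmonic function on this half disc. Its value at $\xi+ir/4$ is at most $C\epsilon^2/r$.

By the Herglotz representation, it has a positive boundary measure $\pi\nu_f$ on $I$, of mass at most $C\epsilon^2$. The imaginary part of $Q(s)+\int_I(\lambda-s)^{-1}d\nu_f(\lambda)$ has zero boundary values on $I$, and Schwarz reflection gives the extension. Uniqueness follows from the Stieltjes inversion formula.
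\end{proof}

By polarization, $\int f\,Tg$ has the same representation with a signed measure $\nu_{f,g}$. This measure is symmetric and bilinear in $(f,g)$, and $\nu_{f,f}=\nu_f\ge0$. The Cauchy--Schwarz inequality, applied on the pieces of a partition, gives
\begin{equation}\label{eq:cs}
|\nu_{f,g}|(J)\le\nu_f(J)^{1/2}\,\nu_g(J)^{1/2}
\end{equation}
for every interval $J\subset I$.

We call $\nu_e$ the \emph{resonance measure} of $P$. We show that it is the only obstruction to improving $P$. To carry estimates across the real axis we use an elementary lemma.

\begin{lem}\label{lem:max}
Let $g$ be a holomorphic map from $\Delta(\xi,2\rho)$ to a Banach space, with $\|g(s)\|\le B(\rho/|\eta|)^n$ for $\eta\ne0$. Then $\|g\|\le3^nB$ on $\Delta(\xi,\rho)$.
\end{lem}

\begin{proof}
Let $w(s)=(s-\xi)^2-9\rho^2/4$. Then $|w|=3\rho|\eta|$ on the circle $|s-\xi|=3\rho/2$, and $|w|\ge\rho^2$ on $\Delta(\xi,\rho)$. Apply the maximum principle to $w^ng$.
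\end{proof}

\begin{prop}\label{prop:improve}
Let $J=(\xi-r/4,\xi+r/4)$. If $\nu_e(J)\le r^{440}$, then $(\xi,r')$ is good for every $r'\in[r/64,r/16]$.
\end{prop}

\begin{proof}
Let $f\in L^2$ be real and independent of $s$. By Proposition~\ref{prop:positive} and \eqref{eq:cs}, we have $|\nu_{f,e}|(J)\le Cr^{220}\|f\|_0$. Therefore
\[
\int f\,W(s)=\int_J\frac{d\nu_{f,e}(\lambda)}{\lambda-s}
\]
defines $W(s)\in L^2$ for non-real $s$, with $\|W(s)\|_0\le Cr^{220}/|\eta|$. It has class $0$, since $\nu_{f,e}=0$ when $\Pi f=0$. Every Fourier coefficient of $Te+W$ extends holomorphically to $\Delta(\xi,r/4)$.

Let $S$ be the projection onto the frequencies of size at most $r^{-4}$, and put
\[
\hat P=S(P-Te-W).
\]
This map is real holomorphic on $\Delta(\xi,r/4)$, and $\hat P(s)$ has class $s$.

Suppose $|\eta|\ge r^3$. By \eqref{eq:first}, $\|P-Te-W-\psi_s\|_0\le Cr^{217}$. Using also \eqref{eq:high} with $k=217$, we find
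\begin{equation}\label{eq:hat}
\|\hat P-\psi_s\|_4\le Cr^{-16}\,r^{217}+Cr^{4\cdot213}\,r^{-3\cdot217}\le Cr^{201}.
\end{equation}

It follows that $\|\hat P-P\|_3\le Cr^{188}$ for $|\eta|\ge r^3$. For $0<|\eta|<r^3$ we have the crude bound $\|\hat P-P\|_3\le Cr^{-12}/|\eta|$. In both cases
\[
\|\hat P-P\|_3\le Cr^{188}(r/|\eta|)^{200}.
\]
Lemma~\ref{lem:max} gives $\|\hat P-P\|_3\le Cr^{188}$ on $\Delta(\xi,r/8)$, and so $\|\hat P'-P'\|_3\le Cr^{187}$ on $\Delta(\xi,r/16)$. Thus $\hat P$ satisfies the first inequality of \eqref{eq:good} with $r'$ in place of $r$.

The map $\cE(\hat P)$ is holomorphic on $\Delta(\xi,r/8)$, with $H^3$ norm at most $Cr^{-4}$. For $|\eta|\ge r^3$, the equation $\cE(\psi_s)=0$ and \eqref{eq:hat} bound this norm by $Cr^{201}$. Hence
\[
\|\cE(\hat P)\|_3\le Cr^{201}(r/|\eta|)^{200}
\]
for all $\eta\ne0$. By Lemma~\ref{lem:max}, $\|\cE(\hat P)\|_3\le Cr^{201}$ on $\Delta(\xi,r/16)$. This is at most $(r/64)^{200}$ when $r_0$ is small.
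\end{proof}

\section{The normal form and the Aubry sets}
\label{sec:proof}

Decrease $r_0$ so that $L_{200}$ satisfies \eqref{eq:good} on $\Delta(0,2r)$ for all $r\le r_0$. Then $(\xi,r)$ is good whenever $|\xi|\le r\le r_0$. For $|\xi|<r_0$ define
\[
R(\xi)=\inf\{r>0:\ (\xi,r')\text{ is good for all }r'\in[r,r_0]\}.
\]
This is the scale at which approximate integrability first fails at $\xi$.

Fix $N$. If $\xi$ is small enough, $L_{200N}$ shows that $(\xi,r)$ is also good for $|\xi|^N\le r\le|\xi|$. Therefore
\begin{equation}\label{eq:flat}
R(\xi)=O(|\xi|^N)\quad\text{as }\xi\to0,\quad\text{for every }N .
\end{equation}

We will also use the following remark. Let $s=\xi+i\eta$ with $R(\xi)<\eta^{1/2}\le r_0$. Then $(\xi,\eta^{1/2})$ is good, so $\psi_s$ and $A(s)$ are defined and holomorphic near $s$.

\begin{prop}\label{prop:zero}
If $R$ vanishes near $0$, then conditions (1) and (2) and the final assertions of Theorem~\ref{thm:main} all hold.
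\end{prop}

\begin{proof}
By the remark, $\psi_s$ is defined at all non-real points of some disc $\Delta(0,2\rho)$. By \eqref{eq:first} with $r=\eta^{1/2}$, we have $\|\Im\psi_s\|_3\le C|\eta|$. So every Fourier truncation of $\psi_s$ extends holomorphically across the real axis, by Schwarz reflection.

By \eqref{eq:high} and Lemma~\ref{lem:max}, these truncations are uniformly bounded in each $H^k$ on $\Delta(0,\rho)$. Hence $s\mapsto\psi_s$ extends to a real holomorphic map from $\Delta(0,\rho)$ to $C^\infty(\T^2)$, with $\cE(\psi_s)=0$. Comparing $\psi_{i\eta}$ with $L_{200}(i\eta)$ gives $\psi_0=0$. The inequality $\Im\psi_s\ge\eta/4$ gives $\partial_s\psi_s\ge\frac14$ for real $s$.

The closed forms $\theta_s=-h(\psi_s)\,dt+\psi_s\,dx$ therefore have graphs that smoothly foliate a neighborhood of $\cT$ in $\{H=E\}$. These graphs are Lagrangian, hence invariant. By \eqref{eq:minmax}, $\sigma(s)=\int h(\psi_s)$, which is real analytic.

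The closed form
\[
\partial_s\theta_s=\partial_s\psi_s\,\big(dx-h_p(\psi_s)\,dt\big)
\]
vanishes along the orbits. Write it as $d(x-\sigma'(s)t+u)$, with $u$ periodic. Since $1+u_x=\partial_s\psi_s>0$, the map $(t,x)\mapsto(t,x+u)$ is a diffeomorphism, and it takes the orbits to lines of slope $\sigma'(s)$.

In particular each graph carries an invariant measure of full support. An invariant Lagrangian graph contains the Aubry set of its class, and all its invariant measures are minimizing \cite{Fat}. So each graph is an Aubry set.
\end{proof}

It remains to prove that convergence forces $R$ to vanish near $0$. If it does not vanish, we can touch it from above by a steep power function.

\begin{lem}\label{lem:envelope}
Suppose $R$ does not vanish identically on any neighborhood of $0$. Then there are an integer $m$ and a number $b>0$, with $1/m$ and $b$ as small as we wish, such that $\varrho(\xi)=(|\xi|/b)^m$ has the following properties.
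\begin{enumerate}
\item $16R(\xi)\le\varrho(\xi)$ for $|\xi|\le b$.
\item There is $\xi_*\ne0$ with $\varrho(\xi_*)\le32R(\xi_*)$ and $\varrho(\xi_*)\le2(b/m)^{50}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $d_m$ be the largest $d\le r_0$ such that $16R\le m^{-100}$ on $(-d,d)$. Then $d_m>0$ by \eqref{eq:flat}, and $d_m\to0$ by hypothesis.

Along the sequence $m=2^{2^j}$, the product of the numbers $1-m^{-1/2}$ is positive. So there are arbitrarily large $m$ with $d_{m^2}\le(1-m^{-1/2})d_m$. For such an $m$, there is $\xi_1\neq0$ with
\[
|\xi_1|\le\big(1-\tfrac12m^{-1/2}\big)d_m,\qquad16R(\xi_1)>m^{-200}.
\]
Define $b$ by
\[
b^{-m}=\sup_{0<|\xi|<d_m}16R(\xi)\,|\xi|^{-m}.
\]
The supremum is finite by \eqref{eq:flat}. Testing it at $\xi_1$ gives $(d_m/b)^m\ge m^{-200}e^{\sqrt m/2}>1$. Hence $b<d_m$, and (1) holds.

Choose $\xi_*$ at which at least half of the supremum is attained. Then $\varrho(\xi_*)\le32R(\xi_*)\le2m^{-100}$, so $|\xi_*|<b$. Since $b$ is small, \eqref{eq:flat} also gives $32R(\xi_*)\le2b^{100}$. The geometric mean of these two bounds gives (2).
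\end{proof}

\begin{prop}\label{prop:landau}
If the asymptotic series of $\sigma$ at $0$ converges, then $R$ vanishes near $0$.
\end{prop}

\begin{proof}
Suppose not. Take $m,b,\varrho,\xi_*$ from Lemma~\ref{lem:envelope}, and set
\[
\mu=b/m,\qquad k=500m,\qquad r_*=\varrho(\xi_*)\le2\mu^{50}.
\]
The constants $c,C$ below do not depend on $m$ or $b$. Note that $k$ is even and
\begin{equation}\label{eq:weight}
b^k|\xi|^{-k}=\varrho(\xi)^{-500}.
\end{equation}
Define $0<b_1<b_2<b$ by $\varrho(b_1)=\mu^2$ and $\varrho(b_2)=2\mu^2$. For $0<|\xi|\le b_2$,
\begin{equation}\label{eq:slow}
\frac{m\,\varrho(\xi)}{|\xi|}=\mu^{-1}\varrho(\xi)^{1-1/m}\le2\mu^{1/2}.
\end{equation}
So $\varrho$ and $|\xi|^{-k}$ change by a factor less than $2$ over a distance $\varrho(\xi)$.

\emph{Part 1: a contour integral.}
Let $A_0$ be the primitive of the sum of the series of $\sigma$, with $A_0(0)=0$. It is real holomorphic near $0$. By Lemma~\ref{lem:formal},
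\[
\cA(L_N(s))=A_0(s)+O(|s|^{N+1}),
\]
and this holds for complex $s$ since both functions are holomorphic.

Consider the region
\[
\Omega=\{\xi+i\eta:\ |\xi|\le b_2,\ \varrho(\xi)^2\le\eta\le b\},
\]
and let $\gamma$ be its lower boundary, oriented from left to right. By the remark after \eqref{eq:flat}, the function $B=A-A_0$ is holomorphic near each point of $\Omega\setminus\{0\}$, and $|B|\le C$.

Near $0$ in $\Omega$, the height $\eta$ is bounded below by a positive multiple of $|s|^{2m}$. Proposition~\ref{prop:exact} thus applies to $P=L_N(s)$ for all large $N$, and shows that $B$ vanishes to infinite order at $0$ within $\Omega$. We may therefore apply Cauchy's theorem to $s^{-k}B(s)$ on $\Omega$. Since $|s|\ge b_1$ on $\partial\Omega\setminus\gamma$, we get
\begin{equation}\label{eq:cauchy}
\Big|\int_\gamma s^{-k}B(s)\,ds\Big|\le Cb_1^{-k}.
\end{equation}

\emph{Part 2: localization.}
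By \eqref{eq:slow}, there are points $\xi_j$ with $0<|\xi_j|\le b_1$ and smooth functions $\varphi_j\ge0$ with the following properties, where $r_j=\varrho(\xi_j)$.
\begin{itemize}
\item $\sum_j\varphi_j(\xi)=1$ for $0<|\xi|\le b_1$.
\item $\varphi_j$ is supported in $(\xi_j-r_j/3,\xi_j+r_j/3)$, these intervals have bounded overlap, and $|\varphi_j^{(l)}|\le C_lr_j^{-l}$.
\item One of the points is $\xi_*$, and its function equals $1$ on the interval $J_*=(\xi_*-r_*/4,\xi_*+r_*/4)$.
\end{itemize}
The last property is arranged by choosing this function $\varphi_*$ first, and multiplying a standard partition of unity by $1-\varphi_*$. All supports lie in $(-b_2,b_2)$, and $\sum_jr_j\le C$.

Let $n=564$, and extend $\varphi_j$ to the plane by
\[
\tilde\varphi_j(\xi+i\eta)=\sum_{l=0}^n\varphi_j^{(l)}(\xi)\frac{(i\eta)^l}{l!},\qquad\text{so that}\quad|\bar\partial\tilde\varphi_j|\le C|\eta|^nr_j^{-n-1}.
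\]
On $\gamma\setminus\{0\}$, the function $1-\sum_j\tilde\varphi_j$ is bounded, and it vanishes where $|\xi|<b_1$. By \eqref{eq:cauchy},
\begin{equation}\label{eq:sum}
\sum_j\Im\int_\gamma\tilde\varphi_j\,s^{-k}B\,ds\le Cb_1^{-k}.
\end{equation}

Each pair $(\xi_j,r_j)$ is good, because $r_j>R(\xi_j)$. Choose a corresponding map $P_j$, with error $e_j$, operator $T_j$ and resonance measure $\nu_j$. Put
\[
B_j=\cA(P_j)-A_0-\frac12\int e_j\,T_je_j .
\]
This function is holomorphic on the upper half of $\Delta(\xi_j,r_j)$, and $|B_j|\le C/\eta$. By Proposition~\ref{prop:positive}, on $\Delta(\xi_j,r_j/2)$ it is the sum of a real holomorphic function and
\[
\frac12\int\frac{d\nu_j(\lambda)}{\lambda-s}.
\]
So the imaginary part of its distributional boundary value is $\frac\pi2\nu_j$.

Above the support of $\varphi_j$, the curve $\gamma$ has height between $r_j^3$ and $4r_j^2$. There $|B-B_j|\le Cr_j^{564}$, by \eqref{eq:second}. We now apply Stokes' formula to $\tilde\varphi_js^{-k}B_j$ between $\gamma$ and the real axis. The area term is at most
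\[
C|\xi_j|^{-k}\,r_j\int_0^{4r_j^2}\eta^{n-1}r_j^{-n-1}\,d\eta\le C|\xi_j|^{-k}r_j^{564}.
\]
Consequently,
\[
\Im\int_\gamma\tilde\varphi_j\,s^{-k}B\,ds\ge\frac\pi2\int\varphi_j(\lambda)\,\lambda^{-k}\,d\nu_j(\lambda)-C|\xi_j|^{-k}r_j^{564}.
\]

\emph{Part 3: positivity.}
Since $k$ is even, all the integrals against the measures $\nu_j$ are nonnegative. In \eqref{eq:sum} we keep only the one attached to $\xi_*$, with measure $\nu_*$. Multiplying by $b^k$ and using \eqref{eq:weight}, we obtain
\begin{equation}\label{eq:final}
c\,r_*^{-500}\,\nu_*(J_*)\le C\mu^{-1000}+C\sum_jr_j^{64}\le C\mu^{-1000}.
\end{equation}

On the other hand, $r_*/32\le R(\xi_*)\le r_*/16$. By the definition of $R$, the pair $(\xi_*,r')$ fails to be good for some $r'\in[r_*/64,r_*/16]$. Proposition~\ref{prop:improve} then gives $\nu_*(J_*)>r_*^{440}$. So the left side of \eqref{eq:final} is at least $c\,r_*^{-60}\ge c\,\mu^{-3000}$. This is a contradiction when $\mu$ is small.
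\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (1) holds, Propositions~\ref{prop:landau} and \ref{prop:zero} give all the other assertions.

Assume (2). The leaves near $\cT$ are given by real solutions $\tilde\psi_s$ of $\cE=0$, smoothly parametrized by their class $s$, with $\tilde\psi_0=0$. Differentiating the equation at $s=0$ gives $(D+\omega)\Pi\,\partial_s\tilde\psi_s=0$, so $\partial_s\tilde\psi_s=1$ there.

Hence there is $r_1>0$ such that, for $|\xi|<r_1$ and $r<r_1$, the Taylor polynomial of degree $200$ of $s\mapsto\tilde\psi_s$ at $\xi$ satisfies \eqref{eq:good} on $\Delta(\xi,r)$. The pairs with $|\xi|<r_1\le r\le r_0$ are already known to be good. Thus $R$ vanishes near $0$, and Proposition~\ref{prop:zero} applies. The foliation it produces is the given one, since each given leaf contains the Aubry set of its class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:length}]
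By homogeneity we may take $E=\frac12$. On the two-torus, $\ell(k)$ is the stable norm of $k$ (Hedlund's theorem, see \cite{Ban}), and the stable norm is the support function of $\{\alpha\le\frac12\}$. In our coordinates, the norm of $(1,w)$ for $w$ near $\omega$ is therefore
\[
\beta(w)=\max_s\big(sw-\sigma(s)\big),
\]
where $s$ ranges over a neighborhood of $0$.

The quadratic coefficient of $\sigma$ is positive. So $\beta$ has an asymptotic series at $\omega$, which is the formal Legendre transform of the series of $\sigma$. By hypothesis, $\beta$ agrees with a real analytic function along a sequence of rationals tending to $\omega$. Its asymptotic series is thus the Taylor series of that function, and converges. Taking the Legendre transform again gives condition (1). Theorem~\ref{thm:main} and homogeneity complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:div}]
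Suppose the normal form converges at a KAM torus of energy $E$. In the foliation of Proposition~\ref{prop:zero}, the slope $\sigma'(s)$ is not constant, since $\sigma''(0)>0$. A leaf with rational slope is filled with periodic orbits, and these are degenerate. This proves the first assertion. The second follows from the bumpy metric theorem \cite{Ano}, which states that all closed geodesics of a $C^\infty$ generic metric are nondegenerate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ano}
D.~V. Anosov.
\newblock On generic properties of closed geodesics.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 46, 1982.

\bibitem{Arn}
M.-C. Arnaud.
\newblock Green bundles, Lyapunov exponents and regularity along the supports of the minimizing measures.
\newblock {\em Ann. Inst. H. Poincaré Anal. Non Linéaire}, 29:989--1007, 2012.

\bibitem{Ban}
V.~Bangert.
\newblock Mather sets for twist maps and geodesics on tori.
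\newblock {\em Dynamics Reported}, 1:1--56, 1988.

\bibitem{BP}
J.~Bohr and G.~P. Paternain.
\newblock The transport Oka--Grauert principle for simple surfaces.
\newblock arXiv:2108.05125.

\bibitem{CMS}
C.~Carminati, S.~Marmi, and D.~Sauzin.
\newblock There is only one KAM curve.
\newblock arXiv:1104.2979.

\bibitem{CMSS}
C.~Carminati, S.~Marmi, D.~Sauzin, and A.~Sorrentino.
\newblock On the regularity of Mather's $\beta$-function for standard-like twist maps.
\newblock arXiv:2003.01402.

\bibitem{CIPP}
G.~Contreras, R.~Iturriaga, G.~P. Paternain, and M.~Paternain.
\newblock Lagrangian graphs, minimizing measures and Mañé's critical values.
\newblock {\em Geom. Funct. Anal.}, 8:788--809, 1998.

\bibitem{LS}
R.~de~la Llave and M.~Saprykina.
\newblock Convergence of the Birkhoff normal form sometimes implies convergence of a normalizing transformation.
\newblock {\em Ergodic Theory Dynam. Systems}, 42, 2022.

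\bibitem{EFK}
L.~H. Eliasson, B.~Fayad, and R.~Krikorian.
\newblock Around the stability of KAM tori.
\newblock {\em Duke Math. J.}, 164, 2015.

\bibitem{Fat}
A.~Fathi.
\newblock {\em Weak KAM theorem in Lagrangian dynamics}.
\newblock Book preprint.

\bibitem{FKT}
C.~Fierobe, V.~Kaloshin, and F.~Trujillo.
\newblock Rigidity of Mather's $\beta$-function on a KAM set for analytic billiards-like maps and unique quasi-analytic continuation.
\newblock arXiv:2608.15401.

\bibitem{Hel}
M.~Helfter.
\newblock Jet rigidity of Mather's $\beta$-function and complexified KAM curves holomorphic in potential for analytic standard maps.
\newblock arXiv:2609.15617.

\bibitem{IM}
Yu.~Ilyashenko and V.~Moldavskis.
\newblock Morse--Smale circle diffeomorphisms and moduli of elliptic curves.
\newblock {\em Mosc. Math. J.}, 3, 2003.

\bibitem{KO}
R.~Kenyon and A.~Okounkov.
\newblock Limit shapes and the complex Burgers equation.
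\newblock {\em Acta Math.}, 199:263--302, 2007.

\bibitem{Kri}
R.~Krikorian.
\newblock On the divergence of Birkhoff normal forms.
\newblock {\em Publ. Math. IHÉS}, 135, 2022.

\bibitem{MT}
R.~Magnanini and G.~Talenti.
\newblock On complex-valued solutions to a 2D eikonal equation. Part two: existence theorems.
\newblock {\em SIAM J. Math. Anal.}, 34:805--835.

\bibitem{PM}
R.~Pérez-Marco.
\newblock Convergence or generic divergence of the Birkhoff normal form.
\newblock {\em Ann. of Math. (2)}, 157:557--574, 2003.

\bibitem{Zha}
K.~Zhang.
\newblock On the tangent cones of Aubry sets.
\newblock arXiv:1709.02860.

\end{thebibliography}

\end{document}
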